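\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\bar\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\mss}{\mu_{\mathrm{ss}}^N}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

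\title[Oscillations in a boundary-driven gradient lattice gas]{Spontaneous oscillations in a boundary-driven gradient lattice gas with two conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the hydrostatic limit is false for diffusive lattice gases with two conservation laws. Our example is one-dimensional, has finitely many states per site and nearest-neighbour interactions, is gradient, and is reversible in the bulk with respect to product measures. It is driven only by two time-independent reservoirs. Its hydrodynamic equation has a unique stationary solution, but this profile is exponentially unlikely in the stationary state. Instead, the stationary process converges to a time-periodic solution with a uniformly distributed phase. This holds for an open set of parameters, and the same bulk dynamics satisfies the hydrostatic limit when the reservoirs are close to each other.
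\end{abstract}
\maketitle

\section{Introduction}

When a diffusive particle system is placed between two reservoirs, its stationary state is expected to concentrate on a time-independent solution of the hydrodynamic equation. This law of large numbers is called the hydrostatic limit. The theory of non-equilibrium stationary states rests on it: the long-range correlations of \cite{Sp}, the Gaussian fluctuations of \cite{LMO} and the quasi-potential of \cite{MFT} all describe deviations from the stationary profile.

\medskip

With one conserved quantity the picture is well established. The hydrostatic limit was proved for gradient lattice gases in \cite{ELS}, for a non-gradient model in \cite{KLO}, in every dimension in \cite{FLM}, and with slow reservoirs in \cite{BMNS}. The underlying reason is that a scalar diffusion equation is a contraction, so that its stationary solution attracts all the others. Recent work has moved on to fluctuations, for which we refer to \cite{LS} and the references there.

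\medskip

Much less is known with several conserved quantities. Boundary-driven models of this kind are studied in \cite{Si,GMO,CL}. Most recently, Da Cunha \cite{DC} obtained the hydrostatic limit and the stationary fluctuations of the exclusion process with energy of \cite{DS}. His proof uses a bound of order $1/N$ on the variance of the empirical measure. This bound comes from the linearity of the currents, which also makes the hydrodynamic equation a pair of uncoupled heat equations. For a general model the equations are coupled and there is no maximum principle. It is noted in \cite[Section II.A]{MFT} that the stationary solution may then fail to be unique. For gradient models, however, it is unique. It is therefore natural to ask whether the hydrostatic limit, and the fluctuation theory built on it, extend to all gradient models with several conservation laws. We show that they do not.

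\medskip

The model we use has two lanes, which carry particles of two kinds. Each lane is stirred at its own speed, and the two lanes exchange particles at each site according to detailed balance. The model is gradient and its equilibrium measures are product measures. Its hydrodynamic equation is a parabolic system $\partial_tq=\partial_x^2\Phi(q)$ with a strictly convex entropy and a symmetric mobility. When the two speeds are equal, this is again a pair of heat equations.

\medskip

Our main result, Theorem \ref{thm:main}, gives an open set of parameters for which the stationary process converges to a non-constant periodic solution of this system, with a uniformly distributed phase. The variance of the empirical measure is then of order one, and macroscopic time correlations never decay. Close to equilibrium the hydrostatic limit does hold (Theorem \ref{thm:near}). Pulling the reservoirs apart therefore produces a transition to a phase in which invariance under time translations is spontaneously broken.

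\medskip

Periodic behaviour is known when the bulk itself is driven. Reaction terms can be derived from irreversible spin flips \cite{DFL}, non-reciprocal interactions produce Hopf bifurcations \cite{GN}, and periodic laws exist for certain irreversible spin systems \cite{KJ}. It is also predicted for diffusive systems conditioned on an atypical current \cite{BD}. In the other direction, reversible dynamics on $\Z$ or $\Z^2$ have no time-periodic laws \cite{JK}. In our model the bulk is reversible and of nearest-neighbour type, the free energy is strictly convex, and there is no external field and no conditioning. We know of no earlier example of sustained oscillations under these conditions, either for a lattice gas or for its hydrodynamic equation.

\medskip

The proof has four steps. The linearized equation reads $A(x)\partial_tw=\partial_x^2w$, where $A(x)$ is a product of two positive matrices. Each $A(x)$ can be symmetrized, but not by the same matrix, and we first use this to produce a pair of imaginary eigenvalues. Second, we observe that two lanes are enough to approximate prescribed thermodynamic and transport coefficients. The mechanism is the one by which fast reactions generate cross-diffusion \cite{BPR,DDJ}. Third, since the stationary state could be carried by any attractor, we need the global dynamics of all weak solutions. We let one coefficient vary logarithmically with the distance to the stationary profile, from its critical value to a value at which the equation is contracting. A compactness argument then confines all solutions defined for all times to the range of the local Hopf theorem. Finally, we exclude the unstable profile by an argument of Freidlin--Wentzell type \cite{FW}, as used for lattice gases in \cite{BG}. We also rely on the entropy method \cite{GPV,KOV} and on weak--strong uniqueness by relative entropy, see for instance \cite{CJ}.

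\subsection*{Outline of the paper}
Section \ref{sec:model} defines the model and Section \ref{sec:results} states the results. Section \ref{sec:pde} collects general facts on the hydrodynamic equation. The critical linear system is built in Section \ref{sec:linear}, and the parameters of the model are chosen in Section \ref{sec:design}. Section \ref{sec:complete} identifies the solutions defined for all times, and Section \ref{sec:stationary} deduces the results on the stationary state. Local equilibrium and the hydrodynamic limit are proved in Section \ref{sec:local}. Two elementary lemmas are proved in the appendices.

\subsection*{General notations}
\begin{itemize}
\item Lattice sites are denoted by $j,l$ and macroscopic positions by $x\in[0,1]$. The coordinates of $w\in\R^2$ are $w_1,w_2$. We write $e_2=(0,1)$ and $E=\diag(0,1)$. The product $a\cdot b$ is bilinear, also for complex vectors, and $\dagger$ denotes transposition.
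\item $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the norm and the inner product of $L^2([0,1],\R^2)$. We set $\|v\|_{-1}^2=\langle v,(-\partial_x^2)^{-1}v\rangle$, with Dirichlet boundary conditions. Integrals with no specified domain are over $x\in[0,1]$.
\item Primes denote derivatives, so that $p''$ is a Hessian matrix. For a convex function $S$ we set $S(q|\tilde q)=S(q)-S(\tilde q)-S'(\tilde q)\cdot(q-\tilde q)$.
\item The positive constants $c,C$ may change from line to line.
\end{itemize}

\section{Definition of the model}\label{sec:model}

\subsection{Bulk dynamics}
Fix an integer $M\ge2$ and let $\mathcal S=\{0,\dots,M\}^2$. Fix two weights $m_1,m_2:\mathcal S\to(0,\infty)$ and two speeds $c_1,c_2>0$. A configuration $\eta$ assigns to each site $j\in\Lambda_N=\{1,\dots,N-1\}$ a pair $\eta_j=(\alpha^1_j,\alpha^2_j)\in\mathcal S^2$. The vector $\alpha^i_j$ lists the numbers of particles of the two kinds in lane $i$ at site $j$. Set
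\[
Q_j=\alpha^1_j+\alpha_j^2,\qquad h_j=c_1\alpha^1_j+c_2\alpha^2_j .
\]
Let $\eta^{i;j,l}$ be obtained from $\eta$ by exchanging $\alpha_j^i$ and $\alpha_l^i$. Let $\Pi_jf(\eta)$ be the average of $f$ when $\eta_j$ is replaced by a pair $(a,b)$ with $a+b=Q_j$, chosen with probability proportional to $m_1(a)m_2(b)$. The bulk generator is
\[
\mathscr L_0f(\eta)=\sum_{i=1}^2\sum_{j=1}^{N-2}c_i\big[f(\eta^{i;j,j+1})-f(\eta)\big]+\sum_{j=1}^{N-1}\big[\Pi_jf(\eta)-f(\eta)\big].
\]
A particle can be moved between any two positions by a sequence of these transitions, so the two coordinates of $\sum_jQ_j$ are the only conserved quantities. If the two kinds of particles are given energies $1$ and $2$, this amounts to conservation of mass and energy.

For $\lambda\in\R^2$ define
\[
\nu_\lambda^i(a)=m_i(a)e^{\lambda\cdot a-p_i(\lambda)},\qquad p_i(\lambda)=\log\sum_{a\in\mathcal S}m_i(a)e^{\lambda\cdot a},\qquad \nu_\lambda=\nu^1_\lambda\otimes\nu_\lambda^2 .
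\]
The product measures $\nu_\lambda^{\otimes\Lambda_N}$ are reversible for $\mathscr L_0$. The macroscopic behaviour is governed by the two strictly convex potentials
\begin{equation}\label{eq:potentials}
p=p_1+p_2,\qquad \psi=c_1p_1+c_2p_2 .
\end{equation}
Under $\nu_\lambda$ the means of $Q_j$ and $h_j$ are $q=p'(\lambda)$ and $u=\psi'(\lambda)$. The compressibility is $\chi=p''$ and the mobility is $\sigma=\psi''$. We define $\Phi$ by $u=\Phi(q)$, so that the Einstein relation $\Phi'=\sigma\chi^{-1}$ holds. The density $q$ ranges over the interior of $\K=[0,2M]^2$. By Lemma \ref{lem:S} below, $\Phi$ and $\sigma$ extend to smooth functions of $q\in\K$.

\subsection{Boundary dynamics}
Fix chemical potentials $\lambda_\ell,\lambda_r\in\R^2$. For $i=1,2$, the variable $\alpha_1^i$ is replaced at rate $c_i$ by an independent sample of $\nu^i_{\lambda_\ell}$, and $\alpha^i_{N-1}$ is replaced at rate $c_i$ by an independent sample of $\nu^i_{\lambda_r}$. Let $\mathscr L_N$ be the sum of $\mathscr L_0$ and the generators of these transitions. The model is gradient:
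\begin{equation}\label{eq:gradient}
\mathscr L_NQ_j=h_{j-1}-2h_j+h_{j+1},\qquad h_0:=u_\ell=\psi'(\lambda_\ell),\quad h_N:=u_r=\psi'(\lambda_r).
\end{equation}
We write $\p_\mu$ for the law of the process with generator $N^2\mathscr L_N$ and initial law $\mu$. The process is irreducible, and $\mss$ denotes its stationary measure. For fixed $M$, the \emph{parameters} of the model are $(m_1,m_2,c_1,c_2,\lambda_\ell,\lambda_r)$.

\section{Main results}\label{sec:results}

\subsection{Hydrodynamic limit}
Let $\X$ be the set of measurable functions $[0,1]\to\K$, with the distance $d(q,\tilde q)=\|q-\tilde q\|_{-1}$. It is compact and its topology is the weak one. The empirical profile $\pi^N\in\X$ equals $Q_j$ on $[\frac{j-1}{N-1},\frac j{N-1})$.

We shall need a weak external field as a tool. Given a continuous function $F(t,x)\in\R^2$, let $\p^F_\mu$ be the law of the process in which the rate of $\eta\to\eta^{i;j,j+1}$ is multiplied by
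\[
1+\tfrac1{2N}F(t,j/N)\cdot(\alpha^i_j-\alpha_{j+1}^i).
\]

\begin{definition}
A \emph{solution with field $F$} on a closed interval $I$ is a path $q\in C(I,\X)$, belonging to $L^2(I',H^1)$ for each compact $I'\subset I$, such that
\begin{equation}\label{eq:hydro}
\partial_tq=\partial_x\big(\partial_x\Phi(q)-\sigma(q)F\big),\qquad \Phi(q(t,0))=u_\ell,\quad \Phi(q(t,1))=u_r .
\end{equation}
The equation holds in distributions and the boundary conditions for almost every $t$. When no field is mentioned, $F=0$. A solution is \emph{complete} if $I=\R$. It is \emph{strong} if $\partial_tq$ and $\partial_x^2q$ belong to $L^2(I'\times[0,1])$ for each compact $I'\subset I$.
\end{definition}

\begin{theorem}[Hydrodynamic limit]\label{thm:hydro}
Let $T>0$ and let $\mu^N$ be arbitrary initial laws. Let $\mathbb Q^N$ be either $\p^F_{\mu^N}$, or $\p_{\mu^N}$ conditioned on an event of probability $e^{-o(N)}$, in which case we set $F=0$. Under $\mathbb Q^N$ the laws of $(\pi^N_t)_{t\le T}$ are tight in $\mathcal D([0,T],\X)$, and each limit point is concentrated on solutions with field $F$.
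\end{theorem}

For $F=0$ there is exactly one stationary solution, namely
\[
\bar q=\Phi^{-1}(\bar u),\qquad \bar u(x)=(1-x)u_\ell+xu_r .
\]
By \eqref{eq:gradient}, the stationary mean of $h_j$ equals $\bar u(j/N)$ for all $N$ and all parameters.

\subsection{Hydrostatics and spontaneous oscillations}

\begin{theorem}[Hydrostatic limit close to equilibrium]\label{thm:near}
For any $M,m_1,m_2,c_1,c_2$ there is $r>0$ such that, if $|\lambda_r-\lambda_\ell|\le r$, then $\pi^N\to\bar q$ in probability under $\mss$.
\end{theorem}

Our main result is that this fails far from equilibrium.

\begin{theorem}[Spontaneous oscillations]\label{thm:main}
There exist $M$ and a non-empty open set of parameters for which the following holds. Equation \eqref{eq:hydro}, with $F=0$, has a non-constant periodic strong solution $\gamma$, with period $\mathsf T$ and orbit $\Gamma\not\ni\bar q$, such that:
\begin{enumerate}[label=(\roman*)]
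\item For every $r>0$ there is $c>0$ such that $\mss\big(d(\pi^N,\Gamma)\ge r\big)\le e^{-cN}$ for all large $N$.
\item For every $T>0$, under $\p_{\mss}$, the process $(\pi^N_t)_{t\le T}$ converges in distribution in $\mathcal D([0,T],\X)$ to $(\gamma(t+U))_{t\le T}$, where $U$ is uniform on $[0,\mathsf T]$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For these parameters, a fixed neighbourhood of $\bar q$ has exponentially small stationary probability. Let $\tilde\gamma$ be $\gamma$ minus its time average. For continuous $G,H$ and $t\ge0$, the stationary covariances satisfy
\[
\lim_{N\to\infty}\mathrm{Cov}\big(\langle\pi^N_t,G\rangle,\langle\pi_0^N,H\rangle\big)=\frac1{\mathsf T}\int_0^{\mathsf T}\langle\tilde\gamma(s+t),G\rangle\langle\tilde\gamma(s),H\rangle\dd s .
\]
In particular, for some $G\in C_c^\infty(0,1)$, the fluctuation field $\sqrt N(\langle\pi^N,G\rangle-\E\langle\pi^N,G\rangle)$ has variance of order $N$. Moreover the mixing time of $\mathscr L_N$, divided by $N^2$, tends to infinity.
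\end{corollary}

\begin{remark}
Two conserved quantities are needed. Indeed, every solution satisfies
\begin{equation}\label{eq:Hminus1}
\frac12\frac{\mathrm d}{\mathrm dt}\|q-\bar q\|_{-1}^2=-\big\langle q-\bar q,\Phi(q)-\Phi(\bar q)\big\rangle ,
\end{equation}
and in the scalar case the right-hand side is negative because $\Phi$ is increasing.
\end{remark}

\begin{remark}
The integer $M$ is large and is not explicit, and the weights are designed for the purpose. We do not locate the transition between Theorems \ref{thm:near} and \ref{thm:main}. We also do not claim that weak solutions are unique.
\end{remark}

\section{The hydrodynamic equation}\label{sec:pde}

Let $s$ be the Legendre transform of $p$. Its derivatives blow up on $\partial\K$, so we replace it by a smooth function. The next lemma is proved in Appendix \ref{app:S}.

\begin{lemma}\label{lem:S}
The map $\Phi$ extends to a smooth diffeomorphism from $\K$ onto a closed square, and $\sigma$ extends smoothly to $\K$. Given a compact subset of the interior of $\K$, there is a smooth function $S$ on $\K$, equal to $s$ on that subset and as close to $s$ as we wish in the uniform norm, such that $S''>0$ and
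\begin{equation}\label{eq:S}
\xi\cdot S''(q)\Phi'(q)\xi\ge\frac{|\Phi'(q)\xi|^2}{2\sup\|\sigma\|}\qquad\text{for all }q\in\K,\ \xi\in\R^2 .
\end{equation}
\end{lemma}

Throughout the paper we write
\[
u=\Phi(q),\qquad v=q-\bar q,\qquad w=u-\bar u,\qquad \Lambda=S'\circ\Phi^{-1}.
\]
A solution satisfies $\partial_tv=\partial_x^2w$, with $v,w\in L^2_{\rm loc}H^1_0$. Hence it is continuous in $L^2$, and the chain rule gives
\begin{equation}\label{eq:entropy}
\frac{\mathrm d}{\mathrm dt}\int S(q|\bar q)=-\mathcal D(w),\qquad \mathcal D(w):=\int\partial_x\big(\Lambda(u)-\Lambda(\bar u)\big)\cdot\partial_xw .
\end{equation}
By \eqref{eq:S}, $\xi\cdot\Lambda'\xi\ge|\xi|^2/(2\sup\|\sigma\|)$. Since
\begin{equation}\label{eq:Lambda}
\partial_x\big(\Lambda(u)-\Lambda(\bar u)\big)=\Lambda'(u)\partial_xw+\big(\Lambda'(u)-\Lambda'(\bar u)\big)(u_r-u_\ell),
\end{equation}
we obtain, for a fixed choice of $S$ and with constants independent of the reservoirs,
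\begin{equation}\label{eq:diss}
\mathcal D(w)\ge c\|\partial_xw\|^2-C|u_r-u_\ell|^2\|w\|^2 .
\end{equation}

\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=(\roman*)]
\item The solutions on a compact interval $I$ form a compact subset of $C(I,\X)$. Each of them can be continued for all later times.
\item If $q$ and $\tilde q$ are solutions with the same field and the same initial value, and $\tilde q$ is strong, then $q=\tilde q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:entropy} and \eqref{eq:diss}, solutions are bounded in $L^2(I,H^1)$ and their time derivatives are bounded in $L^2(I,H^{-1})$. They are therefore relatively compact in $C(I,\X)$ and in $L^2(I,L^2)$, and the equation passes to the limit. Every element of $\X$ is a limit of empirical profiles, so Theorem \ref{thm:hydro} provides a solution starting from it. Solutions can be concatenated.

(ii) Let $z=q-\tilde q$ and $\mathcal H=\int S(q|\tilde q)$, which is comparable to $\|z\|^2$. Then
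\[
\mathcal H'=\big\langle\partial_tz,S'(q)-S'(\tilde q)\big\rangle+\int\big[S'(q)-S'(\tilde q)-S''(\tilde q)z\big]\cdot\partial_t\tilde q .
\]
We integrate the first term by parts. The derivative of $S'(q)-S'(\tilde q)$ is $S''(q)\partial_xz+O(|z||\partial_x\tilde q|)$. The difference of the fluxes in \eqref{eq:hydro} is $\Phi'(q)\partial_xz+O(|z|(1+|\partial_x\tilde q|))$. By \eqref{eq:S} and $\|z\|_\infty\le\|\partial_xz\|$,
\[
\mathcal H'\le-c\|\partial_xz\|^2+C(1+\|\partial_x\tilde q\|_\infty^2)\|z\|^2+C\|z\|_\infty\|z\|\|\partial_t\tilde q\|\le C\big(1+\|\tilde q\|_{H^2}^2+\|\partial_t\tilde q\|^2\big)\mathcal H .
\]
Gronwall's lemma concludes the proof.
\end{proof}

\section{A critical linear system}\label{sec:linear}

The linearization of \eqref{eq:hydro} at $\bar q$ is $A(x)\partial_tw=\partial_x^2w$, with $A=\chi\sigma^{-1}$. We call $z\in\mathbb C$ an \emph{eigenvalue of $A$} if $zA\varphi=\varphi''$ for some non-zero $\varphi\in H^1_0$. Equivalently, $-1/z$ is an eigenvalue of the compact operator $\varphi\mapsto(-\partial_x^2)^{-1}(A\varphi)$ on $H^1_0$. We call $A$ \emph{stable} if all its eigenvalues have negative real part. This is the case if $A+A^\dagger>0$ everywhere, because $z\int\bar\varphi\cdot A\varphi=-\int|\varphi'|^2$.

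\begin{proposition}\label{prop:linear}
There are smooth functions $k:\R\to[\frac1{19},19]$, $\beta:\R\to\R_+$ and $A:\R\to\R^{2\times2}$ with the following properties. Outside a compact subset of $(0,1)$, $k=1$, $\beta=0$ and $A$ is a constant multiple of the identity. Moreover:
\begin{enumerate}[label=(\roman*)]
\item The matrix $\chi^0:=A\diag(1,1/k)$ is symmetric and positive definite.
\item $A$ has two simple eigenvalues $\pm\ii\omega$, with $\omega>0$, and its other eigenvalues have negative real part.
\item Let $\varphi,\varphi^*$ be eigenfunctions of $A,A^\dagger$ for the eigenvalue $\ii\omega$, with $\int\varphi^*\cdot A\varphi=1$. Then $\beta\not\equiv0$ and $\im(\varphi_2^*\varphi_2)<0$ on the support of $\beta$.
\item $A+t\beta E$ is stable for $0<t\le17$, and has a positive definite symmetric part for $t=17$. For small $t<0$, its eigenvalue near $\ii\omega$ has positive real part.
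\end{enumerate}
\end{proposition}

\begin{proof}
Let $x_1=1/3$ and $x_2=2/3$. Choose $k$ equal to $19$ near $x_1$ and to $1/19$ near $x_2$. Let $\beta_n^1$ be a smooth probability density supported within distance $1/n$ of $x_1$, and set $\beta_n^2(x)=\beta^1_n(1-x)$ and $\beta_n=\beta_n^1+\beta_n^2$. For $\tau\in[-1,18]$ define
\[
B_\tau=\begin{pmatrix}5&19\\1&5+\tau\end{pmatrix},\qquad A_{n,\tau}=\frac1nI+\beta^1_nB_\tau+\beta_n^2B_\tau^\dagger .
\]
We have $\det B_\tau=6+5\tau>0$. With $J=\diag(1,k)$ and $n$ large, $JA_{n,\tau}$ is symmetric and bounded below by $c(1/n+\beta_n)I$. Thus $A_{n,\tau}$ satisfies (i). For $\tau\ge16$ its symmetric part is positive definite, since $5\cdot21>10^2$.

\emph{Step 1: the limit $n=\infty$.} Since $H^1_0\subset C^{1/2}$, the operators $(-\partial_x^2)^{-1}A_{n,\tau}$ converge in norm on $H^1_0$, uniformly in $\tau$, to the operator in which $A_{n,\tau}$ is replaced by $\delta_{x_1}B_\tau+\delta_{x_2}B_\tau^\dagger$. The Green function at the points $x_1,x_2$ takes the values $2/9$ and $1/9$. The non-zero spectrum of the limit is therefore that of
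\[
\frac19\begin{pmatrix}2B_\tau&B_\tau^\dagger\\B_\tau&2B_\tau^\dagger\end{pmatrix}.
\]
Consider the reflection $P=(400+\tau^2)^{-1/2}\left(\begin{smallmatrix}-\tau&20\\20&\tau\end{smallmatrix}\right)$. The matrix $PB_\tau$ is symmetric, with trace $\sqrt{400+\tau^2}$, so that $B_\tau^\dagger=PB_\tau P$. The two planes $\{(\xi,\pm P\xi)\}$ are thus invariant under the $4\times4$ matrix, which acts on them as $\frac19(2\pm P)B_\tau$. Now
\[
\det\big((2\pm P)B_\tau\big)=3(6+5\tau),\qquad \mathrm{tr}\big((2\pm P)B_\tau\big)=20+2\tau\pm\sqrt{400+\tau^2}.
\]
The first trace is always positive. The second has the sign of $\tau$, and has derivative $2$ at $\tau=0$. Hence the limit is stable for $\tau>0$. At $\tau=0$ it has exactly one pair of imaginary eigenvalues $z$, they are simple, and $\re(\mathrm dz/\mathrm d\tau)<0$.

\emph{Step 2: the eigenvalues with $\re z\ge0$ are bounded, uniformly in $\tau$ and in large $n$.} Multiply $zA_{n,\tau}\varphi=\varphi''$ by $J\bar\varphi$ and integrate. This gives
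\[
z\int\bar\varphi\cdot JA_{n,\tau}\varphi+\int\bar\varphi'\cdot J\varphi'=-\int\bar\varphi\cdot J'\varphi' .
\]
Both integrals on the left are positive. Normalizing $\|\varphi'\|=1$, we get $|z|\int(1/n+\beta_n)|\varphi|^2+1\le C\|\varphi\|$. Suppose that $|z|\to\infty$ along a sequence with $n\to\infty$. Along a subsequence, $\varphi$ converges uniformly to a non-zero function vanishing at $0,x_1,x_2,1$, and $z/n$ converges to some $z'$ with $\re z'\ge0$. The limit solves $\varphi''=z'\varphi$ on each of the three intervals. It must then vanish, which is a contradiction.

\emph{Step 3: conclusion.} By Step 2 and norm convergence, for large $n$ the only eigenvalues of $A_{n,\tau}$, $\tau\in[0,18]$ or $|\tau|$ small, that can have $\re z\ge0$ lie on the two conjugate simple branches near the critical pair of Step 1. These branches converge in $C^1$ near $\tau=0$. They therefore cross the imaginary axis transversally at a single value $\tau_n\to0$. With $A=A_{n,\tau_n}$ and $\beta=\beta_n$, we obtain (ii) and (iv).

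First order perturbation theory gives $\mathrm dz/\mathrm d\tau=-\ii\omega\int\beta_n\varphi^*_2\varphi_2$. Hence $\int\beta_n\im(\varphi_2^*\varphi_2)$ has a negative limit as $n\to\infty$. Since $A_{n,\tau}(1-x)=A_{n,\tau}(x)^\dagger$, the function $\varphi^*(x)$ is a multiple of $\varphi(1-x)$, and $\varphi_2^*\varphi_2$ is symmetric about $1/2$. This product converges uniformly as $n\to\infty$, because the limiting eigenvalue is simple. The imaginary part of its limit takes the same value at $x_1$ and $x_2$, and this value is negative. This proves (iii) for large $n$.
\end{proof}

We fix $k,\beta,A$ from now on. Suppose that $\tilde A$ is smooth and that $J\tilde A$ is symmetric and positive definite. For the inner product $\int w\cdot J\tilde A\tilde w$, the operator $\tilde A^{-1}\partial_x^2$ on $H^2\cap H^1_0$ is a first order perturbation of a negative self-adjoint operator. It therefore generates an analytic semigroup on $L^2$, has compact resolvent, and has maximal $L^2$ regularity \cite{dS}.

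\section{Choice of the parameters}\label{sec:design}

Let $g_1,g_2$ be smooth non-decreasing functions on $\R_+$. We require that $g_1(\theta)=\theta$ near $0$ and $g_1=17$ on $[1,\infty)$, and that $g_2=0$ on $[0,1]$ and $g_2=1$ on $[2,\infty)$. For a large constant $C_*$, fixed below, set
\[
\kappa(x,\theta)=g_1(\theta)\beta(x)+g_2(\theta)\big(C_*k(x)-A_{22}(x)-17\beta(x)\big),\qquad A_\theta=A+\kappa(\cdot,\theta)E .
\]
The function $\kappa$ is non-negative and non-decreasing in $\theta$. By Proposition \ref{prop:linear}, \emph{$A_\theta$ is stable for every $\theta\in(0,\infty]$}. For $\theta\ge2$ we have $\chi^0_{22}+\kappa/k=C_*$.

Given $\delta\in(0,1]$ and $\eps>0$, set
\[
\theta(y)=\delta\log(1+y^2/\eps^2),\qquad \beps=\eps e^{1/\delta}.
\]
Then $0\le y\theta'(y)\le2\delta$, and $\theta(y)\ge2$ for $|y|\ge\beps$.

Dividing $p$ and $\psi$ by a common constant, or adding linear functions to them, does not change the equation $\partial_tv=\partial_x^2w$. We call this a change of units. We write $v=V(x,w)$ for the relation between $v$ and $w$ at the point $x$.

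\begin{proposition}\label{prop:design}
There are constants $C_*,c,C,\eps_0>0$ such that, whenever $\delta\in(0,1]$ and $\beps\le\eps_0$, there exist $M$ and a non-empty open set $\mathcal O(\delta,\eps)$ of parameters for which the following holds, in suitable units and with a suitable $S$. For all $x\in[0,1]$ and $q\in\K$:
\begin{enumerate}[label=(\alph*)]
\item $|w|\le C$, \ $c|w|\le|v|\le C|w|$ \ and \ $c|w|^2\le S(q|\bar q)\le C|w|^2$;
\item $v\cdot w\ge c|w|^2-C\beps^2$;
\item $\big|v-Aw-\kappa\big(x,\theta(kw_2)\big)w_2e_2\big|\le C(|w|^2+\beps|w|)$.
\end{enumerate}
In addition:
\begin{enumerate}[label=(\alph*),resume]
\item $\mathcal D(w)\ge c\|\partial_xw\|^2-C\|w\|^2$ for every admissible profile with $w\in H^1_0$;
\item $\partial_wV(\cdot,0)$ has an eigenvalue with positive real part within distance $C\eps$ of $\ii\omega$;
\item if $\delta$ is fixed and $\eps\to0$ then, uniformly over $\mathcal O(\delta,\eps)$, the function $\eps^{-1}V(x,\eps W)$ converges in $C^8([0,1]\times\{|W|\le1\})$ to
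\[
V_0(x,W)=AW+\kappa\big(x,\delta\log(1+k^2W_2^2)\big)W_2e_2 .
\]
\end{enumerate}
\end{proposition}

We first construct two potentials $p^\circ,\psi^\circ$ on $\R^2$, and then approximate them by potentials of the form \eqref{eq:potentials}. In the rest of this section, constants do not depend on $\delta$, $\eps$ or $M$.

\subsection{The potentials}
Let $P''=\chi^0_{11}$ and $B'=\chi_{12}^0$ on $\R$. The function $B$ is bounded. For $r>0$ define
\begin{align*}
\psi^\circ(\lambda)&=\tfrac12\lambda_1^2+\tfrac{19}2\lambda_2^2-\big(19-1/k(\lambda_1)\big)r^2\big(1-\cos(\lambda_2/r)\big),\\
p_*(\lambda)&=P(\lambda_1)+B(\lambda_1)\,r\sin(\lambda_2/r)+\tfrac12C_*\lambda_2^2 .
\end{align*}
We have $\partial_2^2\psi^\circ\ge1/19$, $\partial_1^2\psi^\circ=1+O(r^2)$ and $\partial_1\partial_2\psi^\circ=O(r)$. Also $\partial_1^2p_*=\chi_{11}^0+O(r)$. We fix $r$ so small that $\psi^\circ$ is uniformly convex and $\partial_1^2p_*\ge c$. Then $p_*$ is uniformly convex for large $C_*$.

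Let $\bar\lambda=(x,0)$. Then $(\psi^\circ)'(\bar\lambda)=(x,0)$ and $(\psi^\circ)''(\bar\lambda)=\diag(1,1/k(x))$. With error terms that do not depend on $C_*$,
\begin{align*}
p_*'(\lambda)-p_*'(\bar\lambda)&=\big(P'(\lambda_1)-P'(x)+O(|\lambda_2|),\ C_*\lambda_2+O(|\lambda-\bar\lambda|)\big),\\
(\psi^\circ)'(\lambda)-(\psi^\circ)'(\bar\lambda)&=\big(\lambda_1-x+O(|\lambda_2|),\ \partial_2\psi^\circ(\lambda)\big).
\end{align*}
Moreover $|\partial_2\psi^\circ|\le C|\lambda_2|$ and $\lambda_2\partial_2\psi^\circ\ge\lambda_2^2/19$. The product of these two vectors is therefore at least $c(\lambda_1-x)^2-C|\lambda_2||\lambda-\bar\lambda|+C_*\lambda_2^2/19$. We fix $C_*$ so large that
\begin{equation}\label{eq:monotone}
\big(p_*'(\lambda)-p_*'(\bar\lambda)\big)\cdot\big((\psi^\circ)'(\lambda)-(\psi^\circ)'(\bar\lambda)\big)\ge c|\lambda-\bar\lambda|^2\qquad\text{for all }\lambda\in\R^2,\ x\in[0,1].
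\end{equation}

We now modify $p_*$ near the line $\lambda_2=0$ by setting
\[
p^\circ(\lambda)=p_*(\lambda)-\int_0^{\lambda_2}y\Big(C_*-\chi^0_{22}(\lambda_1)-\frac{\kappa(\lambda_1,\theta(y))}{k(\lambda_1)}\Big)\dd y-\eps\,\frac{\beta(\lambda_1)}{k(\lambda_1)}(1-\cos\lambda_2).
\]
The integrand vanishes for $|y|\ge\beps$. Hence $(p^\circ)'=p_*'+O(\beps)$ on $\R^2$, and $(p^\circ)''=p_*''+O(\beps)$ for $|\lambda_2|\ge\beps$. For $|\lambda_2|\le\beps$,
\[
(p^\circ)''=\chi^0(\lambda_1)+k^{-1}\big(\kappa+\lambda_2\theta'(\lambda_2)\partial_\theta\kappa\big)E+O(\beps),
\]
where the coefficient of $E$ is non-negative and bounded. Thus $cI\le(p^\circ)''\le CI$ if $\eps_0$ is small.

Let $V^\circ(x,w)$ be the relation between $v=(p^\circ)'(\lambda)-(p^\circ)'(\bar\lambda)$ and $w=(\psi^\circ)'(\lambda)-(\psi^\circ)'(\bar\lambda)$. We can write $p^\circ$ as the sum of three terms. The first is a fixed smooth function with Hessian $\chi^0(x)$ at $\bar\lambda$. The second is $\int_0^{\lambda_2}y\kappa(\lambda_1,\theta(y))/k(\lambda_1)\dd y$. The third is the term of order $\eps$. For $|w|\le1$ this gives
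\[
v=\chi^0(x)(\lambda-\bar\lambda)+\frac{\lambda_2\,\kappa(x,\theta(\lambda_2))}{k(x)}e_2+O(|w|^2+\eps|w|),\qquad \lambda-\bar\lambda=(w_1,kw_2)+O(|w|^2).
\]
The function $y\mapsto y\kappa(x,\theta(y))$ is Lipschitz, uniformly in $\delta$ and $\eps$. So $V^\circ$ satisfies (c) for $|w|\le1$. The same decomposition gives (f), since $\eps^{-1}(\lambda-\bar\lambda)\to(W_1,kW_2)$ in $C^\infty$ when $w=\eps W$. Finally $\partial_wV^\circ(\cdot,0)=A-\eps\beta E$, which satisfies (e) by Proposition \ref{prop:linear}(iv).

\subsection{Realization with two lanes}
Choose speeds $0<c_1<c_2$ such that $2c_1(p^\circ)''\le(\psi^\circ)''\le\frac12c_2(p^\circ)''$ on $\R^2$, and set
\[
p_1^\circ=\frac{c_2p^\circ-\psi^\circ}{c_2-c_1},\qquad p_2^\circ=\frac{\psi^\circ-c_1p^\circ}{c_2-c_1}.
\]
These functions are uniformly convex, have bounded Hessians, and satisfy $p^\circ=p_1^\circ+p_2^\circ$ and $\psi^\circ=c_1p^\circ_1+c_2p^\circ_2$. From the explicit formulas, $(p_i^\circ)'(\lambda)=D_i\lambda+O(1)$ with $D_i$ diagonal and positive. Let $s_i$ be the Legendre transform of $p_i^\circ$. Then $cI\le s_i''\le CI$ and $s_i'(y)=D_i^{-1}y+O(1)$.

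Let $L$ be a large constant, $K=[-L,L]^2$ and $\Theta=(M+1)/(2L)$. Divide $K$ into $(M+1)^2$ equal square cells, with centres $y(a)=\Theta^{-1}(a+(\frac12,\frac12))-(L,L)$ for $a\in\mathcal S$. We choose
\[
m_i(a)=e^{-\Theta s_i(y(a))},\qquad\lambda_\ell=(0,0),\qquad\lambda_r=(1,0).
\]
After a change of units, $p_i$ becomes
\[
p_i^M(\lambda)=\Theta^{-1}\log\sum_{a\in\mathcal S}e^{\Theta[\lambda\cdot y(a)-s_i(y(a))]} .
\]
Let $y^i(\lambda)$ be the maximizer of $\lambda\cdot y-s_i(y)$ over $K$. It equals $(p_i^\circ)'(\lambda)$ whenever either of the two lies in the interior of $K$. The next lemma is proved in Appendix \ref{app:laplace}.

\begin{lemma}\label{lem:laplace}
On $\R^2$ we have $|(p_i^M)'-y^i|\le C\Theta^{-1/2}$ and $(p_i^M)''\le CI$. As $M\to\infty$, $p_i^M$ converges to $p_i^\circ$, with all derivatives, locally uniformly on the set where $y^i$ is in the interior of $K$.
\end{lemma}

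\begin{proof}[Proof of Proposition \ref{prop:design}]
Take $L$ so large that $y^1,y^2$ are in the interior of $K$ for all $\lambda$ such that $|(\psi^\circ)'(\lambda)|\le3$. For fixed $\delta,\eps$, Lemma \ref{lem:laplace} shows that $V\to V^\circ$ in $C^8([0,1]\times\{|w|\le1\})$ as $M\to\infty$. We take $M$ so large that their distance is less than $\eps^2$ and that (e) is preserved. This gives (f), and also (c) for $|w|\le1$. For $|w|\ge1$, (c) is trivial since $v$ and $w$ are bounded.

\emph{Proof of (a).} Take $S=s$ on the set where $|w|\le1$ for some $x$, and $|S-s|\le1$ everywhere. For $|w|\le1$, (a) follows from the bounds on the Hessians. For $|w|\ge1$, the point $q$ lies outside a ball of radius $c$ around $\bar q$. So $|v|\ge c$, and $S(q|\bar q)\ge c$ by convexity. For the upper bound, note that $p_i^M(\lambda)\ge\max_a\lambda\cdot y(a)-C$ and $p_i^M(0)\le C$. Hence $|s|\le C$ on $\K$.

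\emph{Proof of (b).} Let $\hat y^i$ be the vector $D_i\lambda$ with each coordinate truncated to $[-L,L]$. It maximizes $\lambda\cdot y-\frac12y\cdot D_i^{-1}y$ over $K$. Adding the variational inequalities satisfied by $y^i$ and $\hat y^i$ gives $(s_i'(y^i)-D_i^{-1}\hat y^i)\cdot(y^i-\hat y^i)\le0$. Hence $|y^i-\hat y^i|\le C$, with $C$ independent of $L$. The coordinates of $\hat y^1$ and $\hat y^2$ have the same signs. With $Y=|y^1|+|y^2|$ and $M$ large, it follows that
\[
v\cdot w\ge cY^2-C,\qquad |w|\le C(Y+1),
\]
with constants independent of $L$. This proves (b) when $Y\ge L_0$, for some $L_0$ independent of $L$. We choose $L>L_0$. If $Y<L_0$, then $y^i=(p_i^\circ)'(\lambda)$. For large $M$, the vectors $v$ and $w$ are then within $O(\beps)$ of the two factors in \eqref{eq:monotone}, and (b) follows. It extends to $\partial\K$ by continuity.

\emph{Proof of (d).} Since $\sigma\le CI$, we have $\xi\cdot\Lambda'\xi\ge c|\xi|^2$ everywhere. Suppose first that $\|w\|_\infty\le1$. There $\Lambda$ is the inverse of $\psi'$, and $\psi$ is close in $C^3$ to the fixed function $\psi^\circ$. So $\Lambda'$ is uniformly Lipschitz, and (d) follows from \eqref{eq:Lambda}. Suppose now that $\|w\|_\infty>1$, so that $1\le2\|w\|\|\partial_xw\|$. Since $\partial_x\bar u$ is constant and $\Lambda(u)-\Lambda(\bar u)$ vanishes at the boundary,
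\[
\mathcal D(w)=\int\partial_x\big(\Lambda(u)-\Lambda(\bar u)\big)\cdot\partial_xu\ge c\|\partial_xu\|^2-C\|\partial_xu\|\ge c\|\partial_xw\|^2-C\|w\|\|\partial_xw\| ,
\]
which implies (d).

Finally, we have only used bounds on $v$, $w$, $\sigma$ and $s$ in the uniform norm, bounds on finitely many derivatives over a compact set, and the position of a simple eigenvalue. For fixed $M$ these quantities depend continuously on the parameters. After adjusting the constants, the estimates therefore hold on a neighbourhood $\mathcal O(\delta,\eps)$.
\end{proof}

\section{Identification of complete solutions}\label{sec:complete}

In this section we prove the following.

\begin{proposition}\label{prop:complete}
There exist $\delta,\eps$ such that, for all parameters in $\mathcal O(\delta,\eps)$, every complete solution belongs to $C(\R,H^2)\cap C^1(\R,L^2)$ and takes values in the interior of $\K$. There is a non-constant periodic solution $\gamma$, with orbit $\Gamma$, such that the complete solutions are
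\begin{itemize}
\item the stationary solution $\bar q$;
\item the time translates of $\gamma$;
\item a non-empty family of solutions that converge in $H^2$ to $\bar q$ as $t\to-\infty$, and to $\Gamma$ as $t\to+\infty$.
\end{itemize}
\end{proposition}

For parameters in $\mathcal O(\delta,\eps)$, let $R$ be the supremum of $\|w(t)\|$ over all complete solutions and all times. The main point is to show that $R$ is much smaller than $\eps$.

\subsection{A priori bounds}
By \eqref{eq:entropy} and parts (a) and (d) of Proposition \ref{prop:design}, every complete solution satisfies
\begin{equation}\label{eq:cacc}
\|w(t)\|^2+\int_{t-1}^t\|\partial_xw\|^2\dd t'\le C\int_{t-2}^t\|w\|^2\dd t'\le CR^2 .
\end{equation}
Since $\int|w|^4\le\|w\|^2\|\partial_xw\|^2$, it follows that
\begin{equation}\label{eq:L4}
\int_{t-1}^t\int|w|^4\le CR^4 .
\end{equation}
By \eqref{eq:Hminus1} and (b), $\frac{\mathrm d}{\mathrm dt}\|v\|_{-1}^2\le-c\|w\|^2+C\beps^2$. Moreover $\|v\|_{-1}\le C\|w\|$ by (a). A complete solution is bounded, so it satisfies $\|v\|_{-1}\le C\beps$ at all times, and then $\int_{t-2}^t\|w\|^2\le C\beps^2$. With \eqref{eq:cacc}, this gives
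\begin{equation}\label{eq:R}
R\le C\beps .
\end{equation}

\subsection{The amplitude of complete solutions}

\begin{lemma}\label{lem:amplitude}
There exist $\delta\in(0,1]$ and $C_0\ge1/\eps_0$ such that $\theta(R)\le C_0\beps$ for all $\eps$ with $\beps\le1/C_0$ and all parameters in $\mathcal O(\delta,\eps)$.
\end{lemma}

\begin{proof}
If not, there is a sequence of models with $\delta_n=1/n$, $\beps_n\le1/n$ and $\vartheta_n:=\theta_n(R_n)>n\beps_n$. We may assume that $\vartheta_n\to\vartheta\in[0,\infty]$. For any choice of complete solutions, set $W_n=w_n/R_n$ and $V_n=v_n/R_n$. By (c), \eqref{eq:L4} and \eqref{eq:R},
\begin{equation}\label{eq:expansion}
V_n=AW_n+\kappa\big(x,\theta_n(kR_nW_{n,2})\big)W_{n,2}\,e_2+O(\beps_n),
\end{equation}
where the error is measured in $L^2$ on bounded time intervals. It is $o(1)$ and also $o(\vartheta_n)$.

\emph{Step 1: the limit is linear.} Since $y\theta_n'(y)\le2\delta_n$, we have
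\[
\big|\kappa\big(x,\theta_n(kR_nW_{n,2})\big)-\kappa(x,\vartheta_n)\big|\,|W_{n,2}|\le C\delta_n\big|\log|kW_{n,2}|\big|\,|W_{n,2}|\le C\delta_n(1+|W_n|^2).
\]
By \eqref{eq:L4}, it follows that $V_n-A_\vartheta W_n\to0$ in $L^2_{\rm loc}L^2$. The sequence $V_n$ is bounded in $L^\infty L^2$, and $\partial_tV_n=\partial_x^2W_n$ is bounded in $L^2_{\rm loc}H^{-1}$. So $V_n$ is relatively compact in $C_{\rm loc}H^{-1}$, and hence $W_n$ is relatively compact in $L^2_{\rm loc}H^{-1}$. As $W_n$ is bounded in $L^2_{\rm loc}H^1_0$, a subsequence converges in $L^2_{\rm loc}L^2$ and almost everywhere. Its limit $W$ is a solution of $A_\vartheta\partial_tW=\partial_x^2W$ on $\R$, bounded in $L^2$.

Choose the solutions so that $\|W_n(0)\|\ge1/2$. Then $W\ne0$ by \eqref{eq:cacc}. Since $A_\vartheta$ is stable for $\vartheta>0$, we must have $\vartheta=0$. By Proposition \ref{prop:linear}(ii), every limit obtained as above is then of the form
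\begin{equation}\label{eq:mode}
W(t,x)=2\re\big(a(t)\varphi(x)\big),\qquad a(t)=a(0)e^{\ii\omega t}.
\end{equation}
Moreover $a_n(t):=\int\varphi^*\cdot V_n(t)$ converges to $a(t)$ locally uniformly.

\emph{Step 2: the next order.} Let $a_n^*$ be the supremum of $|a_n(t)|$ over all complete solutions and all times. By Step 1, $c\le a_n^*\le C$ along a subsequence. Now choose the solutions so that $|a_n(0)|^2\ge(a_n^*)^2-\vartheta_n/n$. Then $a(0)\ne0$ in \eqref{eq:mode} and, with $T=2\pi/\omega$,
\begin{equation}\label{eq:increase}
|a_n(0)|^2-|a_n(-T)|^2\ge-\vartheta_n/n .
\end{equation}
Since $(\varphi^*)''=\ii\omega A^\dagger\varphi^*$, we have $\dot a_n=\ii\omega\int\varphi^*\cdot AW_n$. Hence
\begin{equation}\label{eq:amp}
\frac{\mathrm d}{\mathrm dt}|a_n|^2=2\omega\im\Big(\bar a_n\int\varphi^*\cdot(V_n-AW_n)\Big).
\end{equation}
Set $r_n=R_n/\eps_n$. Along a subsequence, the ratio
\[
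\frac{\theta_n(R_ny)}{\vartheta_n}=\frac{\log(1+r_n^2y^2)}{\log(1+r_n^2)}\le\max(1,y^2)
\]
converges locally uniformly on $\R\setminus\{0\}$ to a positive even function $g$. Indeed, the limit is $y^2$ if $r_n\to0$, it is $1$ if $r_n\to\infty$, and it is the obvious one otherwise. Recall that $\kappa(x,\theta)=\theta\beta(x)$ for small $\theta$, and that $\kappa\le C\theta$ always. The second term of \eqref{eq:expansion}, divided by $\vartheta_n$, therefore converges almost everywhere to $\beta g(kW_2)W_2e_2$. It is bounded by $C(1+|W_n|^3)$, so by \eqref{eq:L4} it converges in $L^1$. From \eqref{eq:increase} and \eqref{eq:amp} we deduce that
\[
\int\beta\,\im\Big(\varphi_2^*\int_{-T}^0\bar a(t)\,g(kW_2)W_2\dd t\Big)\dd x\ge0 .
\]
For $x$ in the support of $\beta$, write $a(t)\varphi_2(x)=\varrho e^{\ii\tau}$ with $\varrho>0$. Then $W_2=2\varrho\cos\tau$ and $\bar a=|a|^2\varphi_2e^{-\ii\tau}/\varrho$. The inner integral is thus equal to
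\[
\frac{2|a|^2}\omega\,\varphi_2(x)\int_0^{2\pi}g(2k\varrho\cos\tau)\cos^2\tau\dd\tau,
\]
which is a positive multiple of $\varphi_2(x)$. This contradicts Proposition \ref{prop:linear}(iii).
\end{proof}

From now on $\delta$ is given by Lemma \ref{lem:amplitude}. As $\eps\to0$, we have $\beps\to0$, and hence $R/\eps\to0$ uniformly over $\mathcal O(\delta,\eps)$.

\subsection{Regularity}
Set $W=w/\eps$. As long as $W$ is small and regular, the equation reads
\begin{equation}\label{eq:quasi}
\partial_tW=\mathsf B(x,W)\partial_x^2W,\qquad \mathsf B(x,W):=\big(\partial_wV(x,\eps W)\big)^{-1}.
\end{equation}
By (f), $\mathsf B$ converges in $C^7$, on a fixed neighbourhood of $W=0$, to $\mathsf B_0=(\partial_WV_0)^{-1}$. Note that $\mathsf B_0(x,0)=A^{-1}$. Let $\mathsf L=A^{-1}\partial_x^2$.

\begin{lemma}\label{lem:reg}
For small $\eps$, every complete solution satisfies $W\in C(\R,H^2)\cap C^1(\R,L^2)$, solves \eqref{eq:quasi}, and has $\sup_t\|W(t)\|_{H^2}\le CR/\eps$.
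\end{lemma}

\begin{proof}
On a time interval $I=[t_0,t_0+4]$, let $\mathsf E=H^1(I,L^2)\cap L^2(I,H^2\cap H^1_0)$, which embeds in $C(I,H^1_0)$. Maximal regularity states that
\[
\|W\|_{\mathsf E}\le C\big(\|W(t_0)\|_{H^1}+\|\partial_tW-\mathsf LW\|_{L^2L^2}\big).
\]
On a small ball of $\mathsf E$, and for small $\eps$, the map $W\mapsto(\mathsf B(x,W)-A^{-1})\partial_x^2W$ has a small Lipschitz constant into $L^2L^2$. By contraction, \eqref{eq:quasi} has a solution with $\|W\|_{\mathsf E}\le C\|W(t_0)\|_{H^1}$ for every small initial value in $H^1_0$. It defines a strong solution of \eqref{eq:hydro}.

By \eqref{eq:cacc}, every unit time interval contains a time $t_0$ at which a given complete solution has $\|W(t_0)\|_{H^1}\le CR/\eps$. By Lemma \ref{lem:basic}(ii), it coincides with the strong solution after $t_0$. Thus $\|W\|_{\mathsf E}\le CR/\eps$ on every interval of length $4$.

Let $\zeta(t)$ be a smooth cut-off function supported in $I$, and $U=\zeta\,(W(\cdot+h)-W)/h$. Subtracting the equations gives
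\[
\|\partial_tU-\mathsf LU\|_{L^2L^2}\le o(1)\|U\|_{\mathsf E}+C\|U\|_{L^\infty L^\infty}\|\partial_x^2W\|_{L^2L^2}+CR/\eps .
\]
The first two terms are absorbed by the maximal regularity estimate, so $\|U\|_{\mathsf E}\le CR/\eps$. Letting $h\to0$, we find that $\partial_tW$ is continuous in $H^1_0$, with norm at most $CR/\eps$. The claim follows from $\partial_x^2W=\mathsf B^{-1}\partial_tW$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:complete}}
We use two classical results.

The first is the centre manifold theorem in Hilbert spaces, see \cite{Mi} and \cite[Chapter 2]{HI}. Let $Z\subset X$ be Hilbert spaces and $\mathsf L:Z\to X$ a bounded operator. Assume that the spectrum of $\mathsf L$ on $\ii\R$ consists of finitely many eigenvalues of finite multiplicity, that the rest of the spectrum is at a positive distance from $\ii\R$, and that $\|(\ii\xi-\mathsf L)^{-1}\|_{X\to X}\le C/|\xi|$ for large real $\xi$. Let $\mathcal N$ be a $C^m$ map, $m\ge2$, from a neighbourhood of $0$ in $Z\times\R$ to $X$, with $\mathcal N(0,\mu)=0$ and $\partial_W\mathcal N(0,0)=0$. Then, for small $\mu$, the equation $\partial_tW=\mathsf LW+\mathcal N(W,\mu)$ has a local invariant manifold. It is a $C^m$ graph over the centre space, jointly in $\mu$, and is tangent to that space when $\mu=0$. The orbits of the reduced vector field solve the equation. The manifold contains every solution that stays, for all real times, in a fixed neighbourhood of $0$ in $Z$.

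The second is the supercritical Hopf theorem in the plane \cite[Chapter 3]{Ku}. Consider a $C^7$ family of vector fields vanishing at $0$, with eigenvalues $\alpha(\mu)\pm\ii\omega(\mu)$. Assume that $\alpha(0)=0$, $\omega(0)>0$, and that the first Lyapunov coefficient at $\mu=0$ is negative. Then there are arbitrarily small neighbourhoods of $0$ with the following property, for all small $\mu$ such that $\alpha(\mu)>0$. The orbits that remain in the neighbourhood for all times are the origin, one periodic orbit around it, and the orbits inside, which go from the origin to the periodic orbit.

\medskip

Suppose that the proposition fails. Then there are $\eps_n\to0$ and parameters in $\mathcal O(\delta,\eps_n)$ for which its conclusion is false. Let $\mathsf B_n$ be the corresponding coefficients in \eqref{eq:quasi}. After passing to a subsequence, $\|\mathsf B_n-\mathsf B_0\|_{C^7}\le2^{-n^2}$. Let $\zeta$ be smooth, supported in $(3/4,3/2)$, with $\zeta(1)=1$. Then
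\[
\mathsf B^\mu=\mathsf B_0+\sum_{n\ge1}\zeta(2^n\mu)(\mathsf B_n-\mathsf B_0)
\]
is of class $C^7$ in $(\mu,x,W)$, and equals $\mathsf B_n$ at $\mu=2^{-n}$. We apply the centre manifold theorem with $X=L^2$, $Z=H^2\cap H^1_0$ and $\mathcal N(W,\mu)=(\mathsf B^\mu(x,W)-A^{-1})\partial_x^2W$. The centre manifold has dimension two.

At $\mu=0$ the equation is $\partial_tV_0(x,W)=\partial_x^2W$, with $V_0=AW+\delta\beta k^2W_2^3e_2+O(|W|^5)$. The quantity $a=\int\varphi^*\cdot V_0(x,W)$ is a local coordinate on the centre manifold, and $W=2\re(a\varphi)+O(|a|^2)$. As in the derivation of \eqref{eq:amp},
\[
\dot a=\ii\omega a-\ii\omega\delta\int\beta k^2\varphi_2^*\big(2\re(a\varphi_2)\big)^3+O(|a|^4).
\]
There is no quadratic term. The first Lyapunov coefficient therefore has the sign of the real part of the coefficient of $a|a|^2$, which is
\[
3\omega\delta\int\beta k^2|\varphi_2|^2\im(\varphi_2^*\varphi_2)<0 .
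\]
By (e), $\alpha(2^{-n})>0$. By Lemma \ref{lem:reg}, for large $n$, all complete solutions of the $n$-th model lie on the centre manifold and in the neighbourhood given by the Hopf theorem. Conversely, the orbits listed in that theorem are complete solutions. So the conclusion holds for the $n$-th model, which is a contradiction.\qed

\section{The stationary picture}\label{sec:stationary}

\subsection{Proof of Theorem \ref{thm:near}}
The map $\psi'$ is Lipschitz, so $|u_r-u_\ell|$ is small. By \eqref{eq:entropy}, \eqref{eq:diss} and the Poincar\'e inequality, every solution satisfies $\|q(t)-\bar q\|\le Ce^{-ct}$. Apply Theorem \ref{thm:hydro} with $\mu^N=\mss$, under which $\pi_T^N$ has the same law as $\pi_0^N$. Every limit point of this law is carried by the ball of radius $Ce^{-cT}$ around $\bar q$, for every $T$.\qed

\subsection{Proof of Theorem \ref{thm:main}}
Fix parameters as in Proposition \ref{prop:complete}. Let $\mathcal B_r=\{q\in\X:d(q,\Gamma)<r\}$.

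\begin{lemma}\label{lem:trap}
For every small $r>0$ there is $T_0$ such that every solution with $q(0)\in\overline{\mathcal B_r}$ satisfies $q(T_0)\in\mathcal B_r$.
\end{lemma}

\begin{proof}
Fix $0<r_0<d(\bar q,\Gamma)$. By Proposition \ref{prop:complete}, a complete solution that lies in $\overline{\mathcal B_{r_0}}$ at all negative times is a translate of $\gamma$.

We claim that, for small $r$, solutions starting in $\overline{\mathcal B_r}$ never leave $\mathcal B_{r_0}$. Otherwise there are solutions $q_n$ with $d(q_n(0),\Gamma)\to0$ that first reach distance $r_0$ at times $t_n$. We use Lemma \ref{lem:basic}(i) to pass to the limit. If $t_n$ has a bounded subsequence, we obtain a solution that starts on $\Gamma$ and leaves it, contrary to Lemma \ref{lem:basic}(ii). If $t_n\to\infty$, a limit of $q_n(t_n+\cdot)$ is a complete solution that lies in $\overline{\mathcal B_{r_0}}$ at negative times and is not on $\Gamma$ at time $0$. This is impossible as well.

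Now fix such an $r$. If there were no suitable $T_0$, we would have solutions $q_n$ staying in $\mathcal B_{r_0}$ with $q_n(n)\notin\mathcal B_r$. A limit of $q_n(n+\cdot)$ gives the same contradiction.
\end{proof}

Fix $r$ and $T_0$ as in the lemma, and consider the Markov chain observed at the times $nT_0$. Write $Y_n=\pi^N_{nT_0}$ and $\mathcal B=\mathcal B_r$.

\subsubsection{Leaving the periodic orbit}
There is $c_0>0$ such that, for large $N$,
\begin{equation}\label{eq:upper}
\p_\eta(Y_1\notin\mathcal B)\le e^{-c_0N}\qquad\text{whenever }\pi^N(\eta)\in\mathcal B .
\end{equation}
Otherwise, along a subsequence, this event would have probability $e^{-o(N)}$ for suitable initial configurations. Conditioning on it and applying Theorem \ref{thm:hydro}, we would obtain a solution contradicting Lemma \ref{lem:trap}.

\subsubsection{Leaving the stationary profile}
Let $\gamma_*$ be a complete solution going from $\bar q$ to $\Gamma$. Let $\zeta:\R_+\to[0,1]$ be smooth, with $\zeta(0)=0$ and $\zeta=1$ on $[1,\infty)$. For $t_0>0$ define
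\[
\tilde q(t)=\bar q+\zeta(t)\big(\gamma_*(t-t_0)-\bar q\big),\qquad F(t,x)=\sigma(\tilde q(t,x))^{-1}\int_0^x\big(\partial_x^2\Phi(\tilde q)-\partial_t\tilde q\big)(t,y)\dd y .
\]
Then $\tilde q$ is a strong solution with field $F$ starting from $\bar q$. The field is continuous and vanishes for $t\ge1$. As $t\to-\infty$ we have $\gamma_*(t)\to\bar q$ in $H^2$, and hence $\partial_t\gamma_*(t)\to0$ in $L^2$. So $\|F\|_\infty\to0$ as $t_0\to\infty$.

The field modifies $O(N)$ rates, each of order $N^2$, by factors $1+O(\|F\|_\infty/N)$, during one unit of time. The relative entropy of $\p^F_\eta$ with respect to $\p_\eta$ is therefore at most $CN\|F\|_\infty^2$. We fix $t_0$ so that this is at most $c_0N/8$. We then fix $n_1$ such that $\tilde q(n_1T_0)\in\mathcal B$.

If $\pi^N(\eta^N)\to\bar q$, then $\p^F_{\eta^N}(Y_{n_1}\in\mathcal B)\to1$, by Theorem \ref{thm:hydro} and Lemma \ref{lem:basic}(ii). By a diagonal argument, there is an open neighbourhood $\mathcal U$ of $\bar q$ such that this probability is at least $1/2$ for all large $N$ and all $\eta$ with $\pi^N(\eta)\in\mathcal U$. The entropy inequality \cite[Appendix 1.8]{KL} then gives
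\begin{equation}\label{eq:lower}
\p_\eta(Y_{n_1}\in\mathcal B)\ge\tfrac14e^{-c_0N/4}\qquad\text{whenever }\pi^N(\eta)\in\mathcal U .
\end{equation}

\subsubsection{Conclusion}
There is $n_2$ such that every solution belongs to the open set $\mathcal U\cup\mathcal B$ at one of the times $0,T_0,\dots,n_2T_0$. Otherwise, by shifting time and using compactness, we would obtain a complete solution avoiding $\mathcal U\cup\mathcal B$ at all multiples of $T_0$. This is excluded by Proposition \ref{prop:complete}. By Theorem \ref{thm:hydro}, for large $N$ and from any configuration, $Y$ therefore visits $\mathcal U\cup\mathcal B$ within $n_2$ steps with probability at least $1/2$. By \eqref{eq:lower}, it visits $\mathcal B$ within $n_3=n_1+n_2$ steps with probability at least $\frac18e^{-c_0N/4}$.

In the stationary chain, entrances into $\mathcal B$ and exits from $\mathcal B$ have the same probability. Using \eqref{eq:upper}, we get
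\[
\tfrac18e^{-c_0N/4}\mss(\pi^N\notin\mathcal B)\le n_3\p_{\mss}(Y_0\notin\mathcal B,\,Y_1\in\mathcal B)=n_3\p_{\mss}(Y_0\in\mathcal B,\,Y_1\notin\mathcal B)\le n_3e^{-c_0N}.
\]
This proves (i) for small $r$, and hence for all $r$.

By (i) and Theorem \ref{thm:hydro}, every limit point of the stationary process is a random solution starting on $\Gamma$. By Lemma \ref{lem:basic}(ii), it has the form $\gamma(\cdot+U)$, with $U$ a random variable in $\R/\mathsf T\Z$, where we take $\mathsf T$ to be the minimal period. By stationarity the law of $U$ is invariant under translations, so it is uniform. This proves (ii).\qed

\begin{proof}[Proof of Corollary \ref{cor}]
The first claim follows from (i). The covariance formula follows from (ii), since the observables are bounded. Choose $G\in C_c^\infty(0,1)$ such that $\langle\tilde\gamma,G\rangle\not\equiv0$. The limiting autocovariance of $\langle\pi^N,G\rangle$ then takes the same positive value at all multiples of $\mathsf T$. If the mixing time were $O(N^2)$ along a subsequence, this autocovariance would decay exponentially in $t$.
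\end{proof}

\section{Local equilibrium property}\label{sec:local}

It remains to prove Theorem \ref{thm:hydro}. We follow the entropy method \cite{GPV,KOV}. Here $\eps$ is a new small parameter, and constants may depend on the model and on $T$.

\subsection{Reference measure and Dirichlet form}
Let $\nu^N=\bigotimes_j\nu_{\lambda_j}$, where $j\mapsto\lambda_j$ is the affine function equal to $\lambda_\ell$ at site $1$ and to $\lambda_r$ at site $N-1$. For a density $f$ with respect to $\nu^N$, set
\[
\mathfrak D_j(f)=\sum_{i=1}^2\nu^N\Big[\big(\sqrt{f(\eta^{i;j,j+1})}-\sqrt{f(\eta)}\big)^2\Big],\qquad \mathfrak D(f)=\sum_{j=1}^{N-2}\mathfrak D_j(f)+\sum_{j=1}^{N-1}\nu^N\Big[\big(\sqrt f-\Pi_j\sqrt f\big)^2\Big].
\]
The measure $\nu^N$ is reversible for the boundary transitions, and $\Pi_j$ is a conditional expectation under it. A nearest-neighbour exchange multiplies $\nu^N(\eta)$ by $1+O(1/N)$. A change of variables and Young's inequality then give, bond by bond,
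\[
\big\langle\sqrt f,\mathscr L_N\sqrt f\big\rangle_{\nu^N}\le-c\,\mathfrak D(f)+C/N .
\]
By the Feynman--Kac bound (see \cite{BMNS} for non-invariant reference measures), any bounded function $\mathcal V_t(\eta)$ satisfies
\begin{equation}\label{eq:FK}
\frac1N\log\E_{\nu^N}\exp\Big(N\int_0^T\mathcal V_t(\eta(t))\dd t\Big)\le C+\int_0^T\sup_f\big\{\nu^N(\mathcal V_tf)-cN\mathfrak D(f)\big\}\dd t .
\end{equation}
Since $\nu^N(\eta)\ge e^{-CN}$ for all $\eta$, in both cases of Theorem \ref{thm:hydro} the relative entropy of $\mathbb Q^N$ with respect to $\p_{\nu^N}$ is at most $CN$.

\subsection{Replacement lemma}
The measures $\nu_\lambda$ extend by continuity to $\lambda\in[-\infty,\infty]^2$, and they are then parametrized continuously by their mean $q\in\K$ (see Appendix \ref{app:S}). For a function $g(\eta_1,\eta_2)$, let $\tilde g(q)$ be its expectation under $\nu_\lambda\otimes\nu_\lambda$. Let $\mathrm{Av}_j$ denote the average over $l\in\{j,\dots,j+\lfloor\eps N\rfloor\}$, and set
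\[
\mathcal V^{N,\eps}=\frac1N\sum_{j=1}^{N-2-\lfloor\eps N\rfloor}\big|\mathrm{Av}_j\,g(\eta_l,\eta_{l+1})-\tilde g(\mathrm{Av}_jQ_l)\big| .
\]

\begin{lemma}\label{lem:replacement}
We have $\displaystyle\lim_{\eps\to0}\limsup_{N\to\infty}\E_{\mathbb Q^N}\int_0^T\mathcal V^{N,\eps}(\eta(t))\dd t=0$.
\end{lemma}

\begin{proof}
Apply the entropy inequality and \eqref{eq:FK} to large multiples of the bounded function $\mathcal V^{N,\eps}$. It suffices to show that $\nu^N(\mathcal V^{N,\eps}f)\to0$ along any sequence with $\eps\to0$, $\eps N\to\infty$ and $N\mathfrak D(f)$ bounded.

Choose $j$ uniformly, and then independent uniform sites $l_1,l_2,\dots$ in its block. Under $f\nu^N$, consider the family $(\eta_{l_1},\eta_{l_1+1},\eta_{l_2},\eta_{l_2+1},\dots)$, and let $\mathbf P$ be a limit point of its law.

An exchange in lane $i$ between sites $l<l'$ is a product of fewer than $2(l'-l)$ nearest-neighbour exchanges. Along this path, $\nu^N(\eta)$ is multiplied by factors $1+O((l'-l)/N)$. By the Cauchy--Schwarz inequality,
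\[
\nu^N\Big[\big(\sqrt{f(\eta^{i;l,l'})}-\sqrt{f(\eta)}\big)^2\Big]\le C(l'-l)\sum_{l\le b<l'}\mathfrak D_b(f).
\]
For two members of the family, the average of the right-hand side over $j$ is at most $C\eps^2N\mathfrak D(f)$, which tends to $0$. Hence $\mathbf P$ is invariant under the exchange of either lane between any two members. Similarly, the second part of $\mathfrak D(f)$ shows that $\mathbf P$ is invariant under the resampling $\Pi$ of any member.

By de Finetti's theorem, $\mathbf P$ is a mixture of i.i.d.\ sequences, with a random marginal $\varpi$ on $\mathcal S^2$. This marginal is a tail function, so it inherits the two invariance properties. The first gives $\varpi=\varpi^1\otimes\varpi^2$. With $f^i=\varpi^i/m_i$, the second says that $f^1(a)f^2(b)$ depends only on $a+b$.

Exchanging $a$ and $b$ shows that $f^1$ and $f^2$ are proportional. Exchanging only their first coordinates shows that $f^1$ is a product of two functions of one variable. Each factor $\phi$ satisfies $\phi(n)\phi(n')=\phi(n+1)\phi(n'-1)$ for $n<M$ and $n'>0$. If $\phi(n)>0$ for some $0<n<M$, then $\phi$ is positive and geometric. Otherwise $\phi(0)\phi(M)=\phi(1)\phi(M-1)=0$, and $\phi$ is carried by one endpoint. In all cases, $\varpi=\nu_\lambda$ for some $\lambda\in[-\infty,\infty]^2$.

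By the law of large numbers, the average of $g(\eta_{l_n},\eta_{l_n+1})$ over $n\le n_0$, minus $\tilde g$ of the average of $Q_{l_n}$, tends to $0$ in $L^1(\mathbf P)$ as $n_0\to\infty$. These sample averages are within $Cn_0^{-1/2}$ of the block averages in $L^2$, uniformly in $N$ and $\eps$. The claim follows because $\tilde g$ is continuous.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hydro}}
Let $G$ be smooth, with $G(0)=G(1)=0$. By \eqref{eq:gradient} and a summation by parts, the drift of $N^{-1}\sum_jG(j/N)\cdot Q_j$ under $\p^F_{\mu^N}$ is
\[
\frac1N\sum_jG''(\tfrac jN)\cdot h_j+u_\ell\cdot G'(0)-u_r\cdot G'(1)+\frac1N\sum_jG'(\tfrac jN)\cdot g(\eta_j,\eta_{j+1})F(t,\tfrac jN)+O(1/N),
\]
where $g=\frac12\sum_ic_i(\alpha_j^i-\alpha_{j+1}^i)^{\otimes2}$. Note that $\tilde h=\Phi$ and $\tilde g=\sigma$. The associated martingale has jumps of size $O(N^{-2})$ and total jump rate $O(N^3)$. By the exponential martingale inequality, it exceeds any given positive level before time $T$ with probability at most $2e^{-cN}$. It therefore vanishes under $\mathbb Q^N$ in both cases.

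Since the drift is bounded and $\X$ is compact, the laws are tight and their limit points are carried by continuous paths. By Lemma \ref{lem:replacement}, these paths satisfy
\begin{equation}\label{eq:weak}
\langle q(t)-q(0),G\rangle=\int_0^t\Big(\langle\Phi(q),G''\rangle+u_\ell\cdot G'(0)-u_r\cdot G'(1)+\langle\sigma(q)F,G'\rangle\Big)\dd t' .
\end{equation}

We turn to the energy estimate. A change of variables gives $|\nu^N((Q_j-Q_{j+1})f)|\le C(\mathfrak D_j(f)^{1/2}+1/N)$. For $G\in C_c^\infty((0,T)\times(0,1))$, set
\[
\mathcal V_t=\frac1N\sum_j\big(\partial_xG(t,\tfrac jN)\cdot Q_j-C_1|G(t,\tfrac jN)|^2\big).
\]
If $C_1$ is large, a summation by parts shows that the right-hand side of \eqref{eq:FK} is bounded, for large $N$, by a constant independent of $G$. Apply the entropy inequality to the maximum over finitely many $G$, let $N\to\infty$, and let the family increase to a dense one. We get
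\[
\E\,\sup_G\int_0^T\big(\langle\partial_xG,q\rangle-C_1\|G\|^2\big)\dd t\le C
\]
under any limit point. Hence $q\in L^2([0,T],H^1)$ almost surely.

Finally, integrate by parts in \eqref{eq:weak}, and take test functions that tend to $0$ in $H^1$ while $G'(0)$ and $G'(1)$ remain fixed. This gives the boundary conditions in \eqref{eq:hydro}.\qed

\appendix

\section{A smooth entropy}\label{app:S}

We prove Lemma \ref{lem:S}. To lighten the notation we rescale $q$ and $u$ so that both range over $[0,1]^2$. This only introduces positive constant factors.

Put $t_a=e^{\lambda_a}/(1+e^{\lambda_a})$ for $a=1,2$. Then $\nu^i_\lambda(n)$ is proportional to $m_i(n)\prod_at_a^{n_a}(1-t_a)^{M-n_a}$, and the normalizing factor is positive on $[0,1]^2$. So $q$, $u$, $\chi$ and $\sigma$ are smooth functions of $t\in[0,1]^2$. The ratios $q_a/t_a$ and $(1-q_a)/(1-t_a)$ are smooth and positive. On the interior and on each open side of the square, $q$ is the gradient of a strictly convex log-Laplace transform, so each of these sets is mapped bijectively onto itself. The Jacobian matrix is invertible in the interior, and triangular with positive diagonal on the boundary. Hence $t\mapsto q$ is a diffeomorphism of the closed square. The same holds for $t\mapsto u$, and therefore for $\Phi$.

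Since $\Phi$ preserves each side, we have $\partial_b\Phi_a=O(q_a(1-q_a))$ for $b\ne a$, and $\partial_a\Phi_a\ge c$ when $q_a$ is close to $0$ or $1$. Moreover, $\lambda_a-\log(q_a/(1-q_a))$ is smooth on the closed square. Thus
\[
s(q)=s_0(q_1)+s_0(q_2)+s_{\rm reg}(q),\qquad s_0(t)=t\log t+(1-t)\log(1-t),
\]
with $s_{\rm reg}$ smooth on the closed square.

For small $\varsigma>0$, let $s_\varsigma$ be smooth on $[0,1]$, equal to $s_0$ on $[\varsigma,1-\varsigma]$, and such that $1/(2\varsigma)\le s_\varsigma''\le s_0''$ elsewhere. Define $S$ by replacing $s_0$ with $s_\varsigma$. Then $S\to s$ uniformly as $\varsigma\to0$. Consider the matrix
\[
\mathsf M=S''\Phi'-\frac{(\Phi')^\dagger\Phi'}{2\sup\|\sigma\|}.
\]
We have $s''\Phi'=(\Phi')^\dagger\sigma^{-1}\Phi'$. So the same matrix with $s$ in place of $S$ is bounded below by $cI$ in the interior. This proves \eqref{eq:S} on $[\varsigma,1-\varsigma]^2$.

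On the rest of the square, the off-diagonal entries of $\mathsf M$ are bounded uniformly in $\varsigma$, because $s_\varsigma''(q_a)\partial_b\Phi_a=O(1)$. If $q_a\notin[\varsigma,1-\varsigma]$, then $\mathsf M_{aa}\ge c/\varsigma-C$. If $q_a\in[\varsigma,1-\varsigma]$, then $\mathsf M_{aa}$ is unchanged by the replacement, so it is at least $c$. At least one diagonal entry is of the first kind. Hence $\xi\cdot\mathsf M\xi\ge0$ for small $\varsigma$. The same argument applied to $S''$, with $s''=\chi^{-1}\ge cI$, shows that $S''>0$.\qed

\section{Laplace asymptotics}\label{app:laplace}

We prove Lemma \ref{lem:laplace}. Write $y^*=y^i(\lambda)$ and $H(y)=s_i(y)-\lambda\cdot y$.

Consider first the probability density proportional to $e^{-\Theta H}$ on $K$. The flux of $(y-y^*)e^{-\Theta H}$ through $\partial K$ is non-negative, since $K$ is convex. The divergence theorem gives $\Theta\,\E[(y-y^*)\cdot H'(y)]\le2$. As $y^*$ minimizes $H$ over $K$, we have $(y-y^*)\cdot H'(y)\ge c|y-y^*|^2$. Hence $\E|y-y^*|^2\le C/\Theta$.

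The integral of $e^{\Theta\lambda\cdot y}$ over a cell is its value at the centre, times a factor that is the same for all cells. Moreover $\Theta s_i$ varies by at most $C$ on each cell. So the law of $y(a)$ under $\nu^i_\lambda$ is comparable, uniformly in $\lambda$, to the law of the centre of the cell containing $y$. It follows that $\E|y(a)-y^*|^2\le C/\Theta$. This proves the first two claims, because $(p_i^M)'$ is the mean of $y(a)$ and $(p_i^M)''$ is $\Theta$ times its covariance.

Now let $\lambda$ range over a compact set on which $y^*$ is in the interior of $K$. By Taylor's formula,
\[
H(y)+p_i^\circ(\lambda)=(y-y^*)\cdot\mathsf H(y,\lambda)(y-y^*),
\]
with $\mathsf H$ smooth and $\mathsf H\ge cI$. Let $\zeta$ be a smooth cut-off function with small support, equal to $1$ near $0$. Inserting $\zeta(y-y^*)$ in the sum $\sum_ae^{-\Theta(H(y(a))+p_i^\circ(\lambda))}$ changes it, and each of its derivatives in $\lambda$, by an exponentially small amount. By Poisson summation, the sum with the cut-off equals
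\[
\Theta\sum_{n\in\Z^2}e^{2\pi\ii\,\Theta n\cdot(y(0)-y^*)}\,\hat g_\Theta(\sqrt\Theta\,n,\lambda),\qquad g_\Theta(\xi,\lambda)=\zeta(\xi/\sqrt\Theta)\,e^{-\xi\cdot\mathsf H(y^*+\xi/\sqrt\Theta,\lambda)\xi},
\]
where the hat denotes the Fourier transform in $\xi$. The function $g_\Theta$ and all its derivatives in $\lambda$ are bounded in the Schwartz space, uniformly in $\Theta$. The terms with $n\ne0$ therefore contribute less than any power of $1/\Theta$, together with their derivatives. The term $\hat g_\Theta(0,\lambda)$ is bounded below by a positive constant and has bounded derivatives. Hence $p_i^M=p_i^\circ+\Theta^{-1}\log\Theta+O(\Theta^{-1})$ in every $C^m$ norm.\qed

\end{document}
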